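# Fourier decay and nonlinearity for invariant measures of positive entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prompted by the question of which invariant measures of the continued fraction map have a Fourier transform that vanishes at infinity, we study measures generated by stationary sequences of digits. Earlier answers require independent digits or a Gibbs property. We show that positive entropy is enough. If an expanding map has iterates whose second derivatives are nonzero almost everywhere, then every ergodic invariant measure with positive entropy and finite Lyapunov exponent has a decaying transform. This covers the continued fraction map, all real-analytic expanding maps of the circle that are not affine, and nonlinear images of positive-entropy measures invariant under multiplication by an integer. The argument rests on the principle that two discrete variables can resonate at the same frequency only if the ratio of their spans lies in a thin set. The entropy assumption cannot be dropped, and no rate of decay holds in this generality.

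**Keywords:** continued fraction; entropy; expanding map; Fourier transform; lattice distribution; Rajchman measure; resonance.

## 1. Introduction

### 1.1. Background: The case of a linear map

Put $e(x)=\exp(2\pi \mathrm ix)$, and for a probability measure $\nu$ on $[0,1]$ write $\hat\nu(\xi)=\int e(\xi x)\,d\nu(x)$. The measure is called *Rajchman* if $\hat\nu(\xi)\to0$ as $|\xi|\to\infty$. If $\nu$ is invariant under $x\mapsto bx \bmod 1$, for an integer $b\ge2$, then

$$\hat\nu(b^jk)=\hat\nu(k)\qquad\text{for all integers } k \text{ and } j\ge0. \tag{1.1}$$

Hence no invariant measure other than Lebesgue measure is Rajchman. This is a lattice effect: the digits contribute on grids whose spans are all commensurable.

Decrouez and Hall [10] studied how lattice effects disappear from sums of independent sample means. They found that the discontinuous term in the Edgeworth expansion is governed by the ratios of the spans of the summands. That term is negligible if, for just one pair of summands, the ratio stays sufficiently far from each rational number. The ratio does not have to converge. In Fourier terms, each summand has peaks on its own dual lattice, and two sets of peaks can meet only when the ratio of spans is rational.

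### 1.2. Contributions of this paper

A similar effect occurs for a nonlinear expanding map $T$. On small scales, the points $x$ and $T^kx$ are copies of one random variable with different spans, and the ratio of the spans is $(T^k)'(x)$. The dual lattice is replaced by the set $\Lambda$ of frequencies at which that variable has a large transform, and the rationals are replaced by the set of quotients of members of $\Lambda$. Positive entropy makes this set of quotients thin, and nonlinearity makes $(T^k)'(x)$ miss it. Therefore few points of an orbit can resonate at a given frequency. By invariance they all have the same transform, and so that transform must be small.

Theorem 1, in Section 2.1, gives the resulting bound. Theorem 2, in Section 2.2, deduces that positive entropy implies the Rajchman property in three standard settings. Neither result assumes any mixing. Section 3 shows in what sense they are best possible, and Section 4 proves Theorem 1.

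### 1.3. Motivation and earlier work

Salem [22] asked whether the measure defined by Minkowski's question mark function is Rajchman. That measure is invariant under the Gauss map, $x\mapsto 1/x \bmod 1$. Building on Kaufman [15] and Queffélec and Ramaré [19], Jordan and Sahlsten [14] took up the general question of which Gauss-invariant measures have decaying transforms. They obtained polynomial decay for a class of Gibbs measures of dimension greater than $\frac12$, and so solved Salem's problem.

A large literature has followed. For Patterson–Sullivan measures, equilibrium states and self-conformal measures see, for example, Bourgain and Dyatlov [8], Sahlsten and Stevens [21], Algom et al. [2, 3] and Baker and Sahlsten [7]. For nonlinear images of self-similar measures see Kaufman [16], Mosquera and Shmerkin [18], Baker and Banaji [5] and Algom et al. [1]. Most of these results give rates. However, all of them assume a product or Gibbs structure, and to our knowledge the problem has been open for general ergodic measures. It is that problem which we address.

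The closest method is that of Baker, Khalil and Sahlsten [6]. They show that the large Fourier coefficients are confined to a sparse set, and then that the derivatives of the dynamics avoid this set. The sparseness property goes back to Kaufman [16] and Tsujii [24]; see also Rossi and Shmerkin [20] and Khalil [17]. Lemma 1 below is a version of it, and its proof borrows from Hochman [12] the idea of smoothing one scale at a time by repeated convolution. The two further steps needed here are the comparison of pairs of points on one orbit, and the use of many such points at once to remove the dependence between digits.

## 2. Main results

### 2.1. A bound for the Fourier transform

Let $\phi_a:[0,1]\to[0,1]$, for $a$ in a finite or countable alphabet, be $C^2$ maps with nonvanishing derivatives, whose images have disjoint interiors. For a word $w=w_1\cdots w_k$, put $\phi_w=\phi_{w_1}\circ\cdots\circ\phi_{w_k}$ and $I_w=\phi_w([0,1])$. Assume that, for constants $C_0\ge1$ and $0<\rho<1$, and for all words $w$ of each length $k$,

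$$|\phi_w'|\le C_0\rho^k,\qquad |\phi_w''|\le C_0|\phi_w'|. \tag{2.1}$$

In particular, with $|I|$ denoting length,

$$e^{-C_0}|I_w|\le|\phi_w'|\le e^{C_0}|I_w|. \tag{2.2}$$

The $\phi_a$ are the inverse branches of an expanding map $T$.

Let $(a_j)_{j\in\mathbb Z}$ be a stationary ergodic sequence of letters, with entropy rate $h$. Write $X_j$ for the point common to the intervals $I_{a_{j+1}\cdots a_{j+k}}$, $k\ge1$. For $i<j$ put $\phi_{i,j}=\phi_{a_{i+1}\cdots a_j}$, so that $X_i=\phi_{i,j}(X_j)$. Let $\nu$ be the common distribution of the $X_j$. Every nonatomic ergodic $T$-invariant measure arises in this way. Define

$$\lambda=-E\log|\phi_{0,1}'(X_1)|,\qquad p_k=P\{\phi_{0,k}''(X_k)=0\}.$$

Thus $\lambda>0$ is the Lyapunov exponent, and $p_k$ is the $\nu$-measure of the set where $(T^k)''$ vanishes.

**Theorem 1.** *Assume that (2.1) holds, that $h>0$ and that $\lambda<\infty$. Then*

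$$\limsup_{|\xi|\to\infty}|\hat\nu(\xi)|^2\le\limsup_{K\to\infty}\frac1K\sum_{k=1}^Kp_k. \tag{2.3}$$

*In particular, $\nu$ is Rajchman if*

$$K^{-1}(p_1+\cdots+p_K)\to0. \tag{2.4}$$

### 2.2. Circumstances where (2.4) holds

**Theorem 2.**

(i) *Every ergodic measure for the Gauss map that has positive entropy, and satisfies $\int\log(1/x)\,d\nu<\infty$, is Rajchman.*

(ii) *Let $T$ be a real-analytic expanding map of the circle that is not affine. Then the Fourier coefficients of every ergodic $T$-invariant measure of positive entropy tend to zero.*

(iii) *Let $\mu$ be ergodic, with positive entropy, for $x\mapsto bx \bmod 1$. Let $g\in C^2[0,1]$ satisfy $g'\ne0$ everywhere and $g''\ne0$ $\mu$-almost everywhere. Then the image of $\mu$ under $g$ is Rajchman.*

Each part follows by checking (2.4). Note that ergodic measures of positive entropy have no atoms.

In case (i), $\phi_a(x)=1/(a+x)$. If $q_{k-1}$ and $q_k$ are the last two denominators of the continued fraction with digits $w$, then

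$$|\phi_w'(x)|=(q_k+q_{k-1}x)^{-2},\qquad \frac{\phi_w''(x)}{\phi_w'(x)}=-\frac{2q_{k-1}}{q_k+q_{k-1}x}.$$

Hence (2.1) holds, every $p_k$ is zero, and $\lambda=2\int\log(1/x)\,d\nu$.

In case (ii), cut the circle at a fixed point of $T$. The inverse branches satisfy (2.1). If $(T^k)''$ had infinitely many zeros, then $T^k$ would be affine. Differentiating $T\circ T^k=T^k\circ T$ would give $T'\circ T^k=T'$, and so the continuous function $T'$ would be constant. This has been excluded, and therefore $p_k=0$.

In case (iii), we may suppose that $g$ maps $[0,1]$ onto itself. Take $\phi_a=g\circ\psi_a\circ g^{-1}$, where $\psi_a(y)=(y+a)/b$. These maps satisfy (2.1). Writing $Y_j=g^{-1}(X_j)$, we have $\phi_{0,k}''(X_k)=0$ if and only if

$$(g''/g')(Y_k)=b^{-k}(g''/g')(Y_0).$$

Thus $p_k\le\mu\{|g''/g'|\le Cb^{-k}\}\to0$.

### 2.3. Some consequences

Together with (1.1), part (ii) gives a dichotomy for analytic expanding maps of the circle. If the map is affine, Lebesgue measure is the only invariant Rajchman measure. Otherwise, every ergodic measure of positive entropy is Rajchman.

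In the second case, the variational principle shows that every compact invariant set of positive topological entropy carries a Rajchman measure. This includes minimal sets, which contain no periodic orbit.

Finally, for each measure $\nu$ in parts (i) and (ii), any distinct integers $n_1,n_2,\ldots$ and any integer $k\neq0$,

$$\int\Big|\frac1J\sum_{j\le J}e(kn_jx)\Big|^2d\nu(x)=\frac1{J^2}\sum_{j,l\le J}\hat\nu\{k(n_j-n_l)\}\to0 .$$

That is, $(n_jx)$ is equidistributed modulo 1 in $\nu$-probability, however sparse the sequence may be.

## 3. Sharpness properties

Throughout this section we assume (2.1) and use only two letters, 1 and 2.

First, positive entropy cannot be replaced by the absence of atoms. We use a category argument like that of Badea and Grivaux [4]. Among shift-invariant distributions on $\{1,2\}^{\mathbb Z}$, those for which $\sup_{\xi>R}|\hat\nu(\xi)|>\frac12$ form an open set. By Dirichlet's theorem this set contains every distribution carried by a periodic orbit. Such distributions are dense, and the ergodic nonatomic distributions are residual (Sigmund [23]). Intersecting over integers $R$, we obtain an ergodic nonatomic $\nu$ that is not Rajchman.

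Secondly, Theorems 1 and 2 admit no rate. Let the digits be the stationary renewal sequence in which runs of 1s are separated by single 2s, the run lengths being independent copies of a nondegenerate variable $\ell$ with finite mean. This sequence is ergodic and has positive entropy. Moreover,

$$P(a_1=\cdots=a_j=1)=(1+E\ell)^{-1}\sum_{i\ge j}P(\ell\ge i). \tag{3.1}$$

Every null sequence has a convex null majorant, and so (3.1) can be made to tend to zero as slowly as we wish. By Esseen's inequality [11], an interval $I$ of length $R^{-2}$ satisfies

$$\nu(I)\le CR^{-2}\int_{|\xi|\le R^2}|\hat\nu(\xi)|\,d\xi\le 2C\Big\{R^{-1}+\sup_{|\xi|\ge R}|\hat\nu(\xi)|\Big\}.$$

Choose $I$ to contain $I_{1\cdots1}$, where the word has the least length $j$ for which $C_0\rho^j\le R^{-2}$. It follows that $\sup_{|\xi|\ge R}|\hat\nu(\xi)|$ can decrease more slowly than any prescribed function tending to zero.

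## 4. Proofs

### 4.1. Preliminary lemmas

Call a distribution *$\delta$-spread* if it gives mass at most $\frac12$ to every closed interval of length $\delta$. We use two classical inequalities.

* *Hoeffding's inequality* [13]. If $V$ has zero mean and lies in an interval of length $r$, then $Ee^{tV}\le e^{t^2r^2/8}$.
* *The Kolmogorov–Rogozin inequality* (see [11]). If at least $s$ of the terms in a sum of independent variables are $\delta$-spread, then the sum gives mass at most $C(r/\delta)s^{-1/2}$ to each interval of length $r\ge\delta$. Here $C$ is an absolute constant.

Put $\ell_k=-\log|I_{a_1\cdots a_k}|$, with $\ell_0=0$, and let $H_k$ be the entropy of $(a_1,\ldots,a_k)$. The intervals $I_w$ with words of a given length have total length at most 1, and so $H_k\le E\ell_k$. In view of (2.2), this gives $H_1<\infty$ and $h\le\lambda$. The ergodic theorem and the Shannon–McMillan–Breiman theorem (see [9] for countable alphabets) imply that, almost surely,

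$$\ell_k/k\to\lambda,\qquad -k^{-1}\log P[a_1\cdots a_k]\to h, \tag{4.1}$$

where $P[w]$ is the probability of the word $w$.

The first lemma shows that a variable which is spread at most scales has few resonant frequencies.

**Lemma 1.** *Given $\eta,\sigma\in(0,1)$, there are an integer $Q\ge2$ and a constant $C$ with the following property, in which $s=Q^2$.*

*Let $Y$ be a random variable, and let $\mathcal G_0,\ldots,\mathcal G_d$ be successively finer countable partitions of the sample space, with $\mathcal G_0$ trivial. Suppose that, on each cell of $\mathcal G_p$, $Y$ lies in an interval of length $Q^{-p}$. Call that cell diffuse if the distribution of $Y$, conditional on it, is $\sigma Q^{-p}$-spread. Let $\mathcal E$ be an event on which the cell of $\mathcal G_p$ fails to be diffuse for at most $\eta d$ values of $p<d$. Put $\chi(\omega)=E\{e(\omega Y);\mathcal E\}$.*

*Then, for $0<\tau\le1$, the set $\{\omega:|\omega|\le Q^d,\ |\chi(\omega)|\ge\tau\}$ is covered by at most $C\tau^{-2s-1}Q^{4\eta d}$ intervals of unit length.*

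*Proof.* Take $2s$ independent copies of the whole model, and put

$$U=Y_1+\cdots+Y_s-Y_{s+1}-\cdots-Y_{2s}.$$

Let $E_p$ denote expectation conditional on the $2s$ cells at level $p$. Define $U_p=E_pU$, $\Delta=U_{p+1}-U_p$ and $R_p=Q^{1-p}$. Conditionally, $\Delta$ is a sum of $2s$ independent centred variables, each lying in an interval of length $Q^{-p}$. Therefore, by Hoeffding's inequality,

$$E_p\exp\{|\Delta|/(\eta R_p)\}\le2\exp\{1/(4\eta^2)\}.$$

Since $Q\ge2$,

$$\frac{|U_p|}{R_p}-\frac{|U_{p+1}|}{R_{p+1}}\le\frac{|\Delta|}{R_p}-\frac{|U_{p+1}|}{2R_{p+1}} .$$

Hölder's inequality, with exponents $1/\eta$ and $1/(1-\eta)$, now gives

$$E_p\,e^{-|U_{p+1}|/R_{p+1}}\le C(\eta)\,e^{-|U_p|/R_p}\big\{E_p\,e^{-|U_{p+1}|/(2R_{p+1})}\big\}^{1-\eta}. \tag{4.2}$$

Call level $p$ good if at least $s$ of the $2s$ cells are diffuse. The conditional mean of $Y$ given $\mathcal G_{p+1}$ is within $Q^{-p-1}$ of $Y$. Hence, if $Q\ge4/\sigma$, each diffuse cell contributes to $\Delta$ a term that is $\frac12\sigma Q^{-p}$-spread. At a good level, the Kolmogorov–Rogozin inequality shows that $\Delta$ gives mass at most $C/(\sigma Q)$ to each interval of length $R_{p+1}$. The expression in braces in (4.2) is then at most $C'/(\sigma Q)$.

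Thus, for sufficiently large $Q$, the factor multiplying $e^{-|U_p|/R_p}$ in (4.2) is at most $Q^{2\eta-1}$ at good levels, and at most $Q^{2\eta}$ at all levels. If $G$ is the number of good levels $p<d$, iteration yields

$$E\big(e^{-|U_d|/R_d}\,Q^{G-2\eta d}\big)\le1 .$$

Let $\mathcal E'$ be the event that $\mathcal E$ occurs in every copy. On $\mathcal E'$ there are at most $2s\eta d$ nondiffuse cells in all, and so $G\ge(1-2\eta)d$. Also, $|U-U_d|\le2QR_d$. Consequently,

$$\int\frac{2R_d\,|\chi(\omega)|^{2s}}{1+4\pi^2R_d^2\omega^2}\,d\omega=E\big(e^{-|U|/R_d};\mathcal E'\big)\le e^{2Q}Q^{-d+4\eta d}.$$

It follows that $\int_{|\omega|\le2Q^d}|\chi|^{2s}\le C(Q)\,Q^{4\eta d}$.

Finally, $|\chi|$ has Lipschitz constant at most $2\pi$. It is therefore at least $\tau/2$ within distance $\tau/(4\pi)$ of any point where it is at least $\tau$. This gives the covering bound. ∎

For $u>0$, let $w(u)$ be the shortest word $a_1\cdots a_k$ for which $\ell_k\ge u$. Let $b_\sigma(u)$ be the probability that the distribution of $X_0$, given $w(u)$, is not $\sigma e^{-u}$-spread.

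**Lemma 2.** *We have* $\displaystyle\lim_{\sigma\to0}\limsup_{L\to\infty}L^{-1}\int_0^Lb_\sigma(u)\,du=0$.

*Proof.* Let $\pi_\infty$ be the distribution of $X_0$ given $(a_j)_{j\le0}$. By the chain rule and the ergodic theorem, the conditional probability of the realised word $a_1\cdots a_k$, given $(a_j)_{j\le0}$, equals $e^{-kh+o(k)}$ almost surely. This tends to zero, and each point of $[0,1]$ has at most two digit expansions. Hence $\pi_\infty$ is almost surely nonatomic.

The distribution of $X_0$ given $a_{1-k},\ldots,a_0$ converges weakly to $\pi_\infty$, almost surely. Therefore, if $\gamma_k(\delta)$ is the probability that the distribution of $X_k$ given $a_1,\ldots,a_k$ is not $\delta$-spread, stationarity gives

$$\lim_{\delta\to0}\limsup_{k\to\infty}\gamma_k(\delta)=0. \tag{4.3}$$

The word $w(u)$ has length $k$ when $\ell_{k-1}<u\le\ell_k$. By (2.1), $k\le C_1L$ whenever $u\le L$ and $L\ge1$. By (2.2),

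$$\ell_k-\ell_{k-1}\le V_k\equiv C_0-\log|I_{a_k}|,\qquad EV_1<\infty .$$

Suppose that $V_k\le A$ and that $X_k$ is conditionally $\delta$-spread. For the values of $u$ just described, $|\phi_{0,k}'|\ge e^{-C_0-A-u}$. Hence $X_0$ is conditionally $\sigma e^{-u}$-spread whenever $\sigma\le\delta e^{-C_0-A}$. For such $\sigma$,

$$\int_0^Lb_\sigma(u)\,du\le\sum_{k\le C_1L}\big\{E(V_1;V_1>A)+A\gamma_k(\delta)\big\}.$$

Choose $A$ large, and then use (4.3). ∎

The last lemma lets us treat two long blocks of digits as independent.

**Lemma 3.** *Let $N$ and $N'$ be integers bounded above and below by positive multiples of $L$. Under $P^*$, let $(a_1,\ldots,a_N)$ and $(a_j)_{j>N}$ be independent, each with its original distribution. Suppose that the event $\mathcal A_L$ depends only on $a_1,\ldots,a_{N+N'}$, and that $P^*(\mathcal A_L)=O(e^{-cL})$ for some $c>0$. Then $P(\mathcal A_L)\to0$ as $L\to\infty$.*

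*Proof.* On these digits, the relative entropy of $P$ with respect to $P^*$ is $D=H_N+H_{N'}-H_{N+N'}$. Since $H_k/k\to h$, we have $D=o(L)$. Relative entropy decreases on passing to the partition formed by $\mathcal A_L$ and its complement, and so

$$P(\mathcal A_L)\log\{1/P^*(\mathcal A_L)\}\le D+\log2 .\qquad∎$$

### 4.2. Proof of Theorem 1

It suffices to treat $\xi\to+\infty$. Put $L=\log\xi$, and fix an integer $K\ge2$ and a number $\alpha\in(0,\frac12)$. We shall choose further constants in the order $M,m,\eta,\sigma,Q,\kappa,\varepsilon$. None depends on $\xi$, and implied constants may depend on all of them.

*Step 1: Groups of indices.* Let $M>K$ be an integer. For $t\ge0$ and $1\le k<k'\le K$, call the pair $(i,i')=(t+k,t+k')$ *curved* if

$$|\phi_{i,i'}''/\phi_{i,i'}'|\ge1/M\quad\text{throughout } I_{a_{i'+1}\cdots a_{t+M}}. \tag{4.4}$$

As $M\to\infty$ the interval in (4.4) shrinks to $X_{i'}$. By continuity we can fix $M$ so that each such pair fails to be curved with probability at most $p_{k'-k}+\alpha^2$.

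Given an integer $m>M$, define the $j$th *group* to be $\{jm+1,\ldots,jm+K\}$, for $j\ge0$. Pairs in this group are tested for curvature with $t=jm$. For $i=jm+k$ in the group, and $v\in\{-1,0,1\}^j$, put

$$F_{i,v}(x)=x+\sum_{l=0}^{j-1}v_l\,\phi_{lm+k,\,i}(x).$$

Then

$$F_{i,v}(X_i)=X_i+\sum_{l=0}^{j-1}v_lX_{lm+k}. \tag{4.5}$$

By (2.1), we can fix $m$ so large that, always,

$$|F_{i,v}'-1|\le\tfrac12,\qquad|F_{i,v}''|\le\{4M(C_0+1)\}^{-1}. \tag{4.6}$$

Take $\eta=h/(300\lambda)$. Using Lemma 2, choose $\sigma$ so that $\int_0^Lb_\sigma\le\frac14\alpha\eta L$ for all large $L$. Let $Q$ and $s$ be as in Lemma 1, and put $\kappa=\eta/(2s+1)$. Choose $\varepsilon>0$ so small that

$$\lambda m\varepsilon\le\tfrac1{200},\qquad\varepsilon(\log9+2hm)\le\frac h{100\lambda},\qquad\varepsilon\log3\le\frac\kappa2. \tag{4.7}$$

We use the groups $j=0,\ldots,n-1$, where $n=\lfloor\varepsilon L\rfloor$.

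*Step 2: Definition of resonance.* Put $N=\lfloor L/(10\lambda)\rfloor$, and let $N'$ be the least integer for which $C_0\rho^{N'}\le e^{-2L}$. Call $a_1\cdots a_N$ the *head*. Let $\mathcal T$ be the event that

$$P[a_1\cdots a_N]\le e^{-hN/2},\qquad P[a_1\cdots a_{nm}]\ge e^{-2hnm}, \tag{4.8}$$

and

$$e^{-0.11L}\le|I_{a_{i+1}\cdots a_N}|\le e^{-0.09L}\qquad\text{for } 0\le i\le nm. \tag{4.9}$$

The logarithm of the length in (4.9) is $\ell_i-\ell_N+O(1)$, and $0\le\ell_i\le\ell_{nm}$. Hence, by (4.1) and (4.7), $P(\mathcal T)\to1$.

Next we consider the digits after the head. Define $w^+(u)$ in the same way as $w(u)$, but from $a_{N+1},a_{N+2},\ldots$. Put $d=\lfloor0.35L/\log Q\rfloor$. Averaging over $u_0\in[0.6L,\,0.6L+\log Q]$ shows that, for large $L$, some nonrandom $u_0$ in this interval satisfies

$$\sum_{p<d}b_\sigma(u_0+p\log Q)\le\frac1{\log Q}\int_0^Lb_\sigma(u)\,du\le\alpha\eta d.$$

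Write $u_p=u_0+p\log Q$. Let $\mathcal E$ be the event that, for all but at most $\eta d$ values of $p<d$, the distribution of $X_N$ given $w^+(u_p)$ is $\sigma e^{-u_p}$-spread. By Markov's inequality, $P(\mathcal E)\ge1-\alpha$.

Put $B=w^+(u_0)$, let $z_B$ be the left endpoint of $I_B$, and define

$$Y=e^{u_0}(X_N-z_B)\in[0,1],\qquad\chi_B(\omega)=E\{e(\omega Y);\mathcal E\mid B\}.$$

Apply Lemma 1 conditionally on $B$, with $\mathcal G_p$ generated by $w^+(u_p)$. We find that, for large $L$ and uniformly in $B$, the set

$$\Lambda_B=\{\omega:|\omega|\le Q^d,\ |\chi_B(\omega)|\ge e^{-\kappa L}\}$$

is covered by at most $e^{3\eta L}$ unit intervals.

For each index $i$ in one of the groups, define

$$\omega_{i,v}=\xi e^{-u_0}(F_{i,v}\circ\phi_{i,N})'(z_B).$$

On $\mathcal T$, results (2.2), (4.6) and (4.9) show that $|\omega_{i,v}|$ lies between constant multiples of $e^{0.29L}$ and $e^{0.31L}$. Thus, for large $L$,

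$$e^{0.28L}\le|\omega_{i,v}|\le Q^d. \tag{4.10}$$

The second derivative of $F_{i,v}\circ\phi_{i,N}$ is $O(e^{-0.09L})$ on $\mathcal T$. Therefore, by Taylor expansion,

$$\xi F_{i,v}(X_i)=\xi F_{i,v}\{\phi_{i,N}(z_B)\}+\omega_{i,v}Y+O(e^{-0.29L}). \tag{4.11}$$

Call $i$ *resonant* if $\omega_{i,v}\in\Lambda_B$ for some $v$. Resonance is determined by the head and $B$. It, and the events $\mathcal T$ and $\mathcal E$, depend only on $a_1,\ldots,a_{N+N'}$.

*Step 3: Proof that the members of a curved pair are rarely both resonant.* Let $\mathcal D$ be the event that $\mathcal T$ holds and that some group contains a curved pair of resonant indices. We claim that

$$P(\mathcal D)\to0. \tag{4.12}$$

Fix $B$. We count the heads for which $\mathcal D$ occurs. First specify:

* the pair $(i,i')$, in at most $nK^2$ ways;
* vectors $v,v'$ for which $\omega_{i,v}$ and $\omega_{i',v'}$ lie in $\Lambda_B$, in at most $9^n$ ways;
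* the word $a_1\cdots a_{nm}$, in at most $e^{2hnm}$ ways, by (4.8);
* unit intervals, from the cover of $\Lambda_B$, containing the two frequencies, in at most $e^{6\eta L}$ ways.

These data determine $F_{i,v}$, $F_{i',v'}$, $\phi_{i,i'}$, $\phi_{0,i'}$ and the interval in (4.4). That interval contains the point $y=\phi_{i',N}(z_B)$. By the chain rule, the ratio of the two frequencies is

$$\frac{\omega_{i,v}}{\omega_{i',v'}}=r(y)\equiv\phi_{i,i'}'(y)\,\frac{F_{i,v}'\{\phi_{i,i'}(y)\}}{F_{i',v'}'(y)}. \tag{4.13}$$

This is the ratio of spans described in Section 1.2. By (4.6), the logarithm of the last fraction has derivative at most $1/(2M)$ in absolute value. Hence, on the interval in (4.4), $\log|r|$ is monotone and its derivative has absolute value at least $1/(2M)$.

In view of (4.10), the two unit intervals determine $\log|r(y)|$ to within $O(e^{-0.28L})$. They therefore confine $y$, and also $\phi_{0,i'}(y)$, to intervals of length $O(e^{-0.28L})$. The point $\phi_{0,i'}(y)$ lies in $I_{a_1\cdots a_N}$. For heads in $\mathcal T$, these intervals have disjoint interiors and lengths at least $e^{-0.11L}$. Consequently at most three heads are consistent with the specified data.

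Under $P^*$ the head is independent of $B$. Using (4.7), (4.8) and the value of $\eta$, we obtain

$$P^*(\mathcal D)\le3nK^2\,9^n\,e^{2hnm+6\eta L-hN/2}=O\big(Le^{-hL/(50\lambda)}\big).$$

Result (4.12) now follows from Lemma 3.

*Step 4: Contribution of the nonresonant indices.* Choose a complex number $c$ with $|c|=1$ and $c\,\hat\nu(\xi)=|\hat\nu(\xi)|$. Put $f_i=\operatorname{Re}\{c\,e(\xi X_i)\}$. By stationarity,

$$Ef_i=|\hat\nu(\xi)|\qquad\text{for every } i. \tag{4.14}$$

Fix $k\in\{1,\ldots,K\}$. Let $J_k$ be the set of nonresonant indices of the form $jm+k$ with $0\le j<n$, and define

$$S_k=\sum_{i\in J_k}f_i,\qquad\Pi_k=\prod_{i\in J_k}(1+\alpha f_i).$$

Expand $\Pi_k$ in exponentials. There are at most $3^n$ terms. By (4.5), each term other than 1 has the form $e\{\pm\xi F_{i,v}(X_i)\}$ with $i\in J_k$, multiplied by a coefficient of modulus at most 1.

Under $P^*$, condition on $B$ and on a head in $\mathcal T$. By (4.10), (4.11) and nonresonance, the integral of such a term over $\mathcal E$ has modulus at most

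$$|\chi_B(\omega_{i,v})|+O(e^{-0.29L})=O(e^{-\kappa L}).$$

Hence, by (4.7), for large $L$,

$$E^*(\Pi_k;\mathcal T\cap\mathcal E)\le1+O(3^ne^{-\kappa L})\le2 .$$

Since $\log(1+x)\ge x-x^2$ for $|x|\le\frac12$, we have $\Pi_k\ge\exp(\alpha S_k-\alpha^2n)$. Therefore

$$P^*\big(\mathcal T\cap\mathcal E\cap\{S_k\ge2\alpha n\}\big)\le2e^{-\alpha^2n}. \tag{4.15}$$

Let $\tilde S_k$ be obtained from $S_k$ by replacing $X_N$, in each $X_i=\phi_{i,N}(X_N)$, by the left endpoint of $I_{a_{N+1}\cdots a_{N+N'}}$. Then $\tilde S_k$ depends only on the first $N+N'$ digits, and $|\tilde S_k-S_k|=O(ne^{-L})$ uniformly. By (4.15), Lemma 3 applies to the event $\mathcal T\cap\mathcal E\cap\{\tilde S_k\ge3\alpha n\}$. It gives

$$P\big(\mathcal T\cap\mathcal E\cap\{S_k\ge4\alpha n\}\big)\to0 .$$

Since $S_k\le n$, $P(\mathcal T)\to1$ and $P(\mathcal E)\ge1-\alpha$, we conclude that

$$ES_k\le\{5\alpha+o(1)\}\,n. \tag{4.16}$$

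*Step 5: Completion of proof of Theorem 1.* Let $Z_j$ be the number of resonant indices in the $j$th group. On $\mathcal T\setminus\mathcal D$, no two of them form a curved pair. On that event, $Z_j^2$ is therefore at most $K$ plus twice the number of pairs in the group that are not curved. By Step 1 and (4.12), uniformly in $j$,

$$K^{-2}EZ_j^2\le\beta_K+\alpha^2+o(1),\qquad\text{where}\quad\beta_K=\frac1K+\frac2{K^2}\sum_{k=1}^{K-1}(K-k)\,p_k. \tag{4.17}$$

Sum (4.14) over the $nK$ indices in the groups, and bound each resonant term by 1. This gives

$$nK|\hat\nu(\xi)|\le\sum_{k=1}^KES_k+\sum_{j=0}^{n-1}EZ_j.$$

Combining this with (4.16), (4.17) and the Cauchy–Schwarz inequality, we find that

$$\limsup_{\xi\to\infty}|\hat\nu(\xi)|\le5\alpha+(\beta_K+\alpha^2)^{1/2}.$$

Let $\alpha\to0$ and then $K\to\infty$. Since

$$\sum_{k<K}(K-k)p_k=\sum_{l<K}(p_1+\cdots+p_l),$$

the upper limit of $\beta_K$ does not exceed the right-hand side of (2.3). This proves the theorem. ∎

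## References

[1] Algom, A., Chang, Y., Wu, M. and Wu, Y.-L. (2024). Van der Corput and metric theorems for geometric progressions for self-similar measures. arXiv:2401.01120.

[2] Algom, A., Rodriguez Hertz, F. and Wang, Z. (2021). Pointwise normality and Fourier decay for self-conformal measures. *Adv. Math.* **393** 108096.

[3] Algom, A., Rodriguez Hertz, F. and Wang, Z. (2023). Polynomial Fourier decay and a cocycle version of Dolgopyat's method for self conformal measures. arXiv:2306.01275.

[4] Badea, C. and Grivaux, S. (2024). Around Furstenberg's times $p$, times $q$ conjecture: times $p$-invariant measures with some large Fourier coefficients. *Discrete Anal.* Paper No. 10.

[5] Baker, S. and Banaji, A. (2025). Polynomial Fourier decay for fractal measures and their pushforwards. *Math. Ann.* **392**.

[6] Baker, S., Khalil, O. and Sahlsten, T. (2024). Fourier decay from $L^2$-flattening. arXiv:2407.16699.

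[7] Baker, S. and Sahlsten, T. (2023). Spectral gaps and Fourier dimension for self-conformal measures with overlaps. arXiv:2306.01389.

[8] Bourgain, J. and Dyatlov, S. (2017). Fourier dimension and spectral gaps for hyperbolic surfaces. *Geom. Funct. Anal.* **27** 744–771.

[9] Chung, K.L. (1961). A note on the ergodic theorem of information theory. *Ann. Math. Statist.* **32** 612–614.

[10] Decrouez, G. and Hall, P. (2013). Normal approximation and smoothness for sums of means of lattice-valued random variables. *Bernoulli* **19** 1268–1293.

[11] Esseen, C.-G. (1968). On the concentration function of a sum of independent random variables. *Z. Wahrsch. Verw. Gebiete* **9** 290–308.

[12] Hochman, M. (2014). On self-similar sets with overlaps and inverse theorems for entropy. *Ann. of Math.* **180** 773–822.

[13] Hoeffding, W. (1963). Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.* **58** 13–30.

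[14] Jordan, T. and Sahlsten, T. (2016). Fourier transforms of Gibbs measures for the Gauss map. *Math. Ann.* **364** 983–1023.

[15] Kaufman, R. (1980). Continued fractions and Fourier transforms. *Mathematika* **27** 262–267.

[16] Kaufman, R. (1984). On Bernoulli convolutions. *Contemp. Math.* **26** 217–222.

[17] Khalil, O. (2023). Exponential mixing via additive combinatorics. arXiv:2305.00527.

[18] Mosquera, C. and Shmerkin, P. (2018). Self-similar measures: asymptotic bounds for the dimension and Fourier decay of smooth images. *Ann. Acad. Sci. Fenn. Math.* **43** 823–834.

[19] Queffélec, M. and Ramaré, O. (2003). Analyse de Fourier des fractions continues à quotients restreints. *Enseign. Math.* **49** 335–356.

[20] Rossi, E. and Shmerkin, P. (2020). On measures that improve $L^q$ dimension under convolution. *Rev. Mat. Iberoam.* **36** 2217–2236.

[21] Sahlsten, T. and Stevens, C. (2024). Fourier transform and expanding maps on Cantor sets. *Amer. J. Math.* **146** 945–982.

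[22] Salem, R. (1943). On some singular monotonic functions which are strictly increasing. *Trans. Amer. Math. Soc.* **53** 427–439.

[23] Sigmund, K. (1974). On dynamical systems with the specification property. *Trans. Amer. Math. Soc.* **190** 285–299.

[24] Tsujii, M. (2015). On the Fourier transforms of self-similar measures. *Dyn. Syst.* **30** 468–484.
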